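\documentclass[a4paper,12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\g}{\mathfrak g}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fs}{\mathfrak s}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\HH}{{\rm H}}
\DeclareMathOperator{\Cox}{Cox}
\DeclareMathOperator{\Gr}{Gr}
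\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ch}{ch}

\begin{document}

\title[The blow-up of the $E_8$ flag variety]{The blow-up of the $E_8$ flag variety at a point is not a Mori dream space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be the complex full flag variety of type $E_8$. We prove that neither the blow-up of $X\times X$ along the diagonal nor the blow-up of $X$ at a point has a finitely generated Cox ring. Thus the algebra formed by the images of the higher Gaussian maps, and the PBW degeneration of the multihomogeneous coordinate ring of $X$, are not finitely generated. The proof uses a fibration of a partial flag variety by curves coming from del Pezzo surfaces of degree one. The same curves show that the conjecture of Lakshmibai, Mehta and Parameswaran fails in large characteristic.
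\end{abstract}

\maketitle

\section{Introduction}

Let $X=G/P$ be a flag variety and let $\mathcal I$ be the ideal sheaf of the diagonal $\Delta\subset X\times X$. For line bundles $\cL_1,\cL_2$ on $X$ the spaces
\begin{equation}\label{filt}
\HH^0\big(X\times X,\mathcal I^n\otimes(\cL_1\boxtimes\cL_2)\big)
\end{equation}
filter the tensor product $\HH^0(\cL_1)\otimes\HH^0(\cL_2)$. The successive quotients are the images of the Gaussian maps from \eqref{filt} to $\HH^0(X,S^n\Omega_X\otimes\cL_1\otimes\cL_2)$. Wahl \cite{W} proposed to study tensor products through these maps, and conjectured that the first of them is surjective for ample bundles. Kumar \cite{K} proved this in characteristic zero. The sum of all the spaces \eqref{filt} is the Cox ring of the blow-up $\Bl_\Delta(X\times X)$, so the filtration as a whole is governed by the geometry of this variety.

Lakshmibai, Mehta and Parameswaran \cite{LMP} conjectured that in positive characteristic the blow-up is Frobenius split compatibly with its exceptional divisor, and they showed that Wahl's conjecture would follow. This LMP-conjecture was proved in type $A$ by Lauritzen and Thomsen \cite{LT}, in type $C$ by Thomsen \cite{T}, and in type $G_2$, for $p\geq 11$, by Hague \cite{H2}. For the minuscule and cominuscule cases see \cite{BL,P} and the references there.

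The fibres of $\Bl_\Delta(X\times X)\to X$ are copies of the blow-up $\Bl_{\rm pt}X$ of $X$ at a point. Hague \cite{H1} showed that the filtration by order of vanishing at a point is dual to the PBW filtration, and noted that it is unknown whether the resulting degenerate coordinate rings are Noetherian. In types $A$, $C$ and $G_2$ the multihomogeneous degenerate ring is generated by its fundamental pieces, by work of Feigin, Fourier and Littelmann \cite{FFL} and of Gornitskii \cite{G1}. In these types $\Bl_{\rm pt}X$ is therefore a Mori dream space in the sense of \cite{HK}; for Grassmannians see also \cite{MR}. A conjecture of Vinberg on essential monomials (see \cite{G2}) would give the same conclusion in every type. Blowing up one point of a toric variety may destroy the Mori dream property \cite{GNW,CT}, but we know of no earlier example of this among flag varieties.

The main result of this paper, Theorem \ref{main}, says that over $\CC$ \emph{the Cox rings of $\Bl_{\rm pt}X$ and $\Bl_\Delta(X\times X)$ are not finitely generated when $X$ is the full flag variety of type $E_8$}. The same holds already for a flag variety of Picard number two. So in type $E_8$ neither Wahl's filtration nor the PBW filtration is generated by finitely many sections, and Vinberg's semigroup is not finitely generated for any homogeneous order. Along the way we find that the LMP-conjecture is false for large $p$.

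The proof has two halves. We first show that a weighted blow-up of $E_8/P_2$ has an open subset which is fibred in complete curves of high genus. Over such a curve, a suitable model of $E_8/P_{2,5}$ is the Grassmann bundle of an explicit vector bundle of rank $8$. We then prove that this vector bundle is semistable and, in general, has infinite projective monodromy. As in Mumford's example \cite[I.10.6]{Ha}, this produces a line bundle which is nef but not semiample.

The curves come from the correspondence between del Pezzo surfaces and $E_8$-bundles on elliptic curves \cite{L,FM}. The idea of moving the elliptic curve in its anticanonical pencil was suggested by Sakai's description of $E_8$ Jacobi forms \cite{Sa}. We also use the grading of order three studied by Vinberg and Elashvili \cite{VE}, whose relation to curves of genus two is developed in \cite{RS,RT}. The construction is special to $E_8$. It does not decide the types $F_4$, $E_6$, $E_7$, nor the finite generation of the subring belonging to the multiples of a single weight.

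\section{Notation}

Except in Corollary \ref{lmp} the ground field is $\CC$. We put $\zeta=e^{2\pi i/3}$.

\subsection{Group setup}
Let $G$ be the simple group of type $E_8$, with Bourbaki numbering. We regard the fundamental weight $\omega=\omega_2$ as a cocharacter $z\mapsto z^\omega$; it satisfies $(\omega,\omega)=8$. It defines a grading $\g=\bigoplus_{j=-3}^3\g_j$ in which $\g_{\pm1},\g_{\pm2},\g_{\pm3}$ have dimensions $56,28,8$. Let $P$, $P^-$, $L$ and $U^-$ be the connected subgroups with Lie algebras $\g_{\geq0}$, $\g_{\leq0}$, $\g_0$ and $\g_{<0}$.

The element $\theta=\zeta^\omega$ has centralizer $H={\rm SL}(V)/\mu_3$, where $\dim V=9$. The Lie algebra of $H$ is $\g_{-3}\oplus\g_0\oplus\g_3$. The group $L\subset H$ is the stabilizer of a decomposition $V=q_0\oplus V_8$, where $q_0$ is a line, and $\omega$ has the weights $8/3$ and $-1/3$ on the two summands. The stabilizer of $q_0$ is $Q=H\cap P$. The $\zeta$-eigenspace of $\theta$ is
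$$\fm=\g_{-2}\oplus\g_1=\wedge^3V^*.$$
The $\g_{-2}$-component of $\gamma\in\fm$ is the alternating form $\gamma(q_0,\cdot,\cdot)$ on $V_8=V/q_0$.

\subsection{A Cartan subspace}\label{cartan}
The following goes back to \cite{VE}. Let $v_a$, $a\in I=\mathbb F_3^2$, be a basis of $V$ with $v_0\in q_0$ and $v_a\in V_8$ for $a\neq0$. For each of the four directions $\pm c$ in $I$, add the trivectors $v_a^*\wedge v_{a+c}^*\wedge v_{a-c}^*$ over the three lines with that direction. Let $\fc\subset\fm$ be the span of the four sums. The linear forms
$$m_c(\gamma)=\gamma(v_0,v_c,v_{-c})=-m_{-c}(\gamma),\qquad c\neq 0,$$
are, up to sign, coordinates on $\fc$.

The four sums are regular semisimple elements of four commuting copies of $\mathfrak{sl}_3$. Hence $m_c(\gamma)\neq0$ for all $c\neq0$ when $\gamma\in\fc$ is regular in $\g$. The centralizer $S$ of $\fc$ is a maximal torus. Its Lie algebra is $\fs=\fc\oplus\fc^-$, where $\theta$ acts on $\fc^-$ by $\zeta^{-1}$. The group $N=N_H(S)$ is finite.

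The group $\Gamma=S\cap H$ has order $\det(1-\theta|_{\fs})=81$. It is therefore generated by the following operators, which fix $\fc$ pointwise:
$$t_c:v_a\mapsto v_{a+c}\quad(c\in I),\qquad \chi:v_a\mapsto\chi(a)v_a\quad(\chi\in\Gamma_0=\Hom(I,\CC^*)).$$

Let $\Lambda\subset\fs$ be the kernel of the exponential map, and write $\mu=\mu^++\mu^-$ according to $\fs=\fc\oplus\fc^-$. The elements $\mu^+$, $\mu\in\Lambda$, form a lattice $\Lambda^+\subset\fc$. With $z_0=(1-\zeta)^{-1}$, the map
$$\mu\mapsto h_\mu=\exp\big((1-\theta^{-1})^{-1}\mu\big)=\exp(\bar z_0\mu^++z_0\mu^-)$$
identifies $\Lambda/(1-\theta)\Lambda$ with $\Gamma$. Thus
$$\tilde A=\fc/(1-\zeta)\Lambda^+\longrightarrow A=\fc/\Lambda^+$$
is a covering with group $\Gamma$.

\subsection{Two flag varieties}
From now on $X=G/P^-$. It has dimension $92$. If $\cL$ is the ample generator of $\Pic X$, then $K_X=-17\cL$, because $56+2\cdot28+3\cdot8=17\cdot8$. Let $e\in X$ be the point fixed by $P$. On the big cell $U^-e$ we use exponential coordinates $x_j\in\g_{-j}$, $j=1,2,3$. The orbit $He\simeq\PP(V)$ meets the big cell in $\{x_1=x_2=0\}$.

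Let $\hat X$ be the flag variety belonging to the nodes $2$ and $5$. It is the Grassmann bundle $\Gr(4,\cV)$ of a homogeneous bundle $\cV$ of rank $8$ on $X$. The action of $U^-$ identifies the part of $\hat X$ over the big cell with $U^-e\times\Gr(4,V_8)$. We fix a $4$-plane $K_0\subset V_8$ and put $\hat e=(e,K_0)$.

\subsection{Weighted blow-ups}\label{blow}
Blow up the big cell along $x_1=x_2=0$, giving $x_1$ weight $2$ and $x_2$ weight $1$. Delete the locus $x_2=0$ from the exceptional divisor, and glue the result to $X\setminus He$. We obtain a smooth variety $Y$ with an exceptional divisor $F$, and
\begin{equation}\label{KY}
K_Y=-17\cL+139F .
\end{equation}
In the pull-back of $\cV$ to $Y$, let $\cV'$ be the subsheaf of sections which lie in $K_0$ modulo $\cO(-3F)$. Put $\hat Y=\Gr(4,\cV')$, and denote the preimage of $F$ in $\hat Y$ again by $F$. If $y$ are the standard affine coordinates on $\Gr(4,V_8)$ centred at $K_0$, then $\ord_F$ is the monomial valuation with weights $(3,2,1,0)$ on $(y,x_1,x_2,x_3)$.

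\section{Finite generation}

For a smooth variety whose Picard group is free of finite rank, the Cox ring is the direct sum of the spaces of sections of all line bundles. A projective variety of this kind is a Mori dream space precisely when its Cox ring is finitely generated \cite{HK}.

\subsection{Changing the valuation}

\begin{lem}\label{change}
If $\Cox(\Bl_{\hat e}\hat X)$ is finitely generated, then so is $\Cox(\hat Y)$.
\end{lem}
\begin{proof}
The two rings are the extended Rees algebras of $\Cox(\hat X)$ for $\mult_{\hat e}$ and $\ord_F$. Write sections as polynomials in $(y,x_1,x_2,x_3)$, using the standard trivializations on the big cell. Let $f$ be an eigenvector of $\omega$. If a monomial of $f$ has degree $n_j$ in $x_j$, then ${\rm wt}(f)=n_1+2n_2+3n_3$ is independent of the monomial, and
\begin{equation}\label{ord}
\ord_F f=3\mult_{\hat e}f-{\rm wt}(f).
\end{equation}
Choose generators of the first ring consisting of the equation of the exceptional divisor and of eigenvectors $f_i$. Then $f$ is a linear combination of products of the $f_i$, each of the same weight as $f$ and of multiplicity at least $\mult_{\hat e}f$. By \eqref{ord} each product has order at least $\ord_Ff$ along $F$. As $\ord_F$ is $\omega$-invariant, the $f_i$ and the equation of $F$ generate the second ring.
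\end{proof}

\subsection{Semiampleness on fibres}
The next lemma is a relative form of the fact that nef bundles on Mori dream spaces are semiample.

\begin{lem}\label{semi}
Let $Y'$ be a smooth variety with finitely generated Cox ring, let $Y^\circ\subset Y'$ be open, and let $Y^\circ\to Z$ be proper and surjective. Let $M,M'$ be line bundles on $Y'$ such that $iM+jM'$ is ample on the fibres for all $i,j>0$. Then $M$ is semiample on a very general fibre.
\end{lem}
\begin{proof}
We may assume that $Z$ is affine. Restricting sections to $Y^\circ$ amounts to inverting the equation of the divisorial part of $Y'\setminus Y^\circ$. By Gordan's lemma, $\bigoplus_{i,j\geq0}\HH^0(Y^\circ,iM+jM')$ is then finitely generated. By base change it surjects onto the corresponding ring of a very general fibre.

Fix a point of such a fibre. The degrees of those generators which do not vanish at the point span a rational cone containing all $(i,j)$ with $i,j>0$. So one of these generators has degree $(i,0)$ with $i>0$.
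\end{proof}

\subsection{Grassmann bundles}
The second part of the following lemma is a variant of a result of Fujiwara \cite{F}.

\begin{lem}\label{grass}
Let $\cN$ be a bundle of rank $8$ on a smooth connected projective curve, and let $M$ be the relative anticanonical bundle of $\Gr(4,\cN)$.
\begin{enumerate}
\item If $\cN$ is semistable, then $M$ is nef.
\item If $M$ is semiample, then $\cN$ is polystable. With the curve and the determinant fixed, there are only countably many such $\cN$.
\end{enumerate}
\end{lem}
\begin{proof}
In (1) the direct image of $M$ is semistable of degree zero, hence nef, and its pull-back surjects onto $M$.

In (2), sections generating a multiple $kM$ give an equivariant map from the ${\rm PGL}_8$-bundle of $\cN$ to a sum of copies of $\HH^0(\Gr(4,8),-kK)$. Its values are tuples without a common zero. A nontrivial one-parameter subgroup has nonzero weights of opposite signs on the fibres of $-K$ at its source and its sink. By the Hilbert--Mumford criterion these tuples are therefore stable points.

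Invariant polynomials give functions on the curve and so are constant on the image. Thus the image is a single orbit with finite stabilizer, and $\PP(\cN)$ has finite structure group. It then comes from one of countably many unitary projective representations of the fundamental group. Both assertions follow.
\end{proof}

\section{Framings}

Put $\Omega=\ZZ[\zeta]$ and $E=\CC/\Omega$, and let $\kappa:\Omega\to\ZZ/3$ be reduction modulo $1-\zeta$. In this section we attach points of $X$ to elements of $\fm$.

\begin{defn}
A \emph{framing} of $\gamma\in\fm$ is a holomorphic map $\varphi:\CC\setminus\Omega\to G$ such that
\begin{enumerate}
\item $\varphi(z+\lambda)=\exp(\bar\lambda\gamma)\varphi(z)\theta^{\kappa(\lambda)}$ for $\lambda\in\Omega$, and $\varphi(\zeta z)=\theta^{-1}\varphi(z)$;
\item $\psi(z)=z^\omega\varphi(z)$ extends holomorphically to $z=0$ as a map to $G$;
\item $\varphi(z_0)=\exp(\bar z_0\gamma)$.
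\end{enumerate}
\end{defn}

\subsection{Bundles}

\begin{lem}\label{gauge}
The rule $f\mapsto z^\omega fz^{-\omega}$ is a bijection from the germs $f:(\CC,0)\to G$ with $f(\zeta z)=\theta^{-1}f(z)\theta$ and $f(0)\in Q$ to the germs which depend only on $z^3$ and take a value in $P^-$ at $0$. It preserves the $L$-component of the value at $0$.
\end{lem}
\begin{proof}
Each group is the semidirect product of $L$ with a pro-unipotent group. For the first, the Lie algebra of the latter consists of series in $\g_3$ and the spaces $z^n\g_j$ with $n\geq1$ and $n+j\equiv0\bmod 3$. Conjugation takes $z^n\g_j$ to $z^{n+j}\g_j$. This gives exactly $\g_{<0}$ and the spaces $z^{3i}\g$, $i\geq1$.
\end{proof}

Let $\cE_\gamma$ be the $G$-bundle on $E$ whose local sections are the maps with $\varphi(z+\lambda)=\exp(\bar\lambda\gamma)\varphi(z)$. Since $\Ad(\theta)\gamma=\zeta\gamma$, it is $\mu_3$-equivariant, the invariant sections being those with $\varphi(\zeta z)=\theta^{-1}\varphi(z)$. Let $\cF_\gamma$ be its modification at the origin in which $\varphi$ counts as a section when $z^\omega\varphi$ is holomorphic. Then $\mu_3$ acts trivially on the fibre of $\cF_\gamma$ at $0$.

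The fixed points of $\mu_3$ on $E'=\CC/(1-\zeta)\Omega$ are the three preimages of $0\in E$. So the pull-back of $\cF_\gamma$ to $E'$ descends to a bundle $\bar\cF_\gamma$ on $E'/\mu_3=\PP^1$.

\begin{lem}\label{exist}
A framing of $\gamma$ exists if and only if $\bar\cF_\gamma$ is trivial, and it is then unique.
\end{lem}
\begin{proof}
A framing is a section of $\bar\cF_\gamma$. Conversely, if $\bar\cF_\gamma$ is trivial, it has a unique section $\varphi$ satisfying (3). The map $\exp(-\gamma)\varphi(z+1)$ is another section, so it equals $\varphi(z)c$ for some $c\in G$. Evaluating at $z=\zeta z_0=z_0-1$ gives $c=\theta$.
\end{proof}

The elements having a framing thus form an open set $\cU\subset\fm$, on which the framing depends holomorphically on $\gamma$. For $\gamma\in\cU$ put
$$g_\gamma=\psi(0)^{-1},\qquad \tau_\gamma=\exp(\bar z_0\gamma)\varphi(-z_0).$$
The relation $-\zeta z_0=-z_0+1$ gives $\tau_\gamma\theta\tau_\gamma^{-1}=\theta^{-1}$. If $h\in Q$ has $L$-component $h_L$, then $h\varphi h^{-1}$ is the framing of $h\gamma$. Hence
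\begin{equation}\label{equiv}
g_{h\gamma}=hg_\gamma h_L^{-1},\qquad \tau_{h\gamma}=h\tau_\gamma h^{-1}.
\end{equation}

\subsection{Periodicity}
For $\mu\in\Lambda$ and $\lambda\in\Omega$ we have $\bar\lambda\mu^++\lambda\mu^-\in\Lambda$. So for $\gamma\in\fc$, multiplication by $\exp(-z\mu^-)$ is an equivariant isomorphism $\cE_\gamma\to\cE_{\gamma+\mu^+}$. If $\varphi$ frames $\gamma$, then $\exp(-z\mu^-)\varphi h_\mu$ frames $\gamma+\mu^+$. With Lemma \ref{gauge} this gives
\begin{equation}\label{period}
g_{\gamma+\mu^+}\in h_\mu^{-1}g_\gamma U^-,\qquad \tau_{\gamma+\mu^+}=h_\mu\tau_\gamma h_\mu .
\end{equation}
The same holds for every $H$-conjugate of $\fc$.

\subsection{A calculation in ${\rm SL}_2$}
Let $\eta\in\g_{-2}$ be a nondegenerate form. It is $L$-conjugate to a sum of root vectors for four orthogonal roots with sum $-\omega$. Hence there is a homomorphism $\iota_\eta:{\rm SL}_2\to G$ taking ${\rm diag}(z,z^{-1})$ to $z^\omega$ and $\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$ to $\exp\eta$. Its image commutes with ${\rm Sp}(\eta)\subset L$.

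Let $n_\eta$ be the image of an antidiagonal matrix. It normalizes $L$ and exchanges $\g_3$ and $\g_{-3}$, so it induces an outer automorphism of ${\rm SL}(V_8)$. This automorphism fixes ${\rm Sp}(\eta)$ pointwise. Therefore it acts on $\Gr(4,V_8)$ by taking orthogonal complements with respect to $\eta$.

\begin{lem}\label{sl2}
We have $\eta\in\cU$, with framing in the image of $\iota_\eta$. Moreover, $g_\eta$ is the image of a matrix, independent of $\eta$, with four nonzero entries.
\end{lem}
\begin{proof}
Let $f_+$ be the unique function with simple poles at $\Omega$, with residue $1$ at $0$, and with $f_+(z+\lambda)=\zeta^{\kappa(\lambda)}f_+(z)$. Put $f_-(z)=-f_+(-z)$. Uniqueness gives $f_\pm(\zeta z)=\zeta^{-1}f_\pm(z)$, so $f_\pm=z^{-1}\pm cz^2+O(z^5)$ for some $c$. A multiple $Z=\nu z^{-1}+O(z^5)$, $\nu\neq0$, of the Weierstrass zeta function satisfies $Z(z+\lambda)=Z(z)+\bar\lambda$ and $Z(\zeta z)=\zeta^{-1}Z(z)$. The matrix
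$$\varphi=\begin{pmatrix}f_+&f_-\\ Zf_++\nu f_+'&Zf_-+\nu f_-'\end{pmatrix}$$
satisfies condition (1) of the definition. The product ${\rm diag}(z,z^{-1})\varphi$ is holomorphic at $0$, with value $\left(\begin{smallmatrix}1&1\\3\nu c&-3\nu c\end{smallmatrix}\right)$.

Hence $\det\varphi=\nu(f_+f_-'-f_+'f_-)$ is an entire elliptic function, equal to $-6\nu c$. It is nonzero because $f_+/f_-$ is not constant. By (1), $\exp(-\bar z_0\eta)\varphi(z_0)$ commutes with $\theta$ and so is diagonal. Dividing $\varphi$ on the right by this diagonal matrix gives the framing.
\end{proof}

\subsection{Behaviour at the origin}
Let $\gamma(s)=s(\eta(s)+\xi(s))$ be a holomorphic germ, with $\eta(s)\in\g_{-2}$ and $\xi(s)\in\g_1$. Assume that $\gamma(\zeta s)=\zeta\gamma(s)$ and that $\eta=\eta(0)$ is nondegenerate. With $r^2=s$ we put
\begin{equation}\label{flat}
\gamma^\flat(r)=\Ad(r^\omega)\gamma(s)=\eta(s)+r^3\xi(s).
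\end{equation}
By Lemma \ref{sl2}, $\gamma^\flat(r)\in\cU$ for small $r$. So $\gamma(s)\in\cU$ for small $s\neq0$.

\begin{lem}\label{local}
There are holomorphic germs $u(s)\in U^-$ and $n(s)\in n_\eta L$ such that
$$g_{\gamma(s)}\in u(s)\,n(s)\,s^\omega\,U^-.$$
They satisfy $u(0)=1$, $u'(0)\neq0$ and $n(0)\in n_\eta\,\omega(\CC^*)$, as well as $u(\zeta s)=\theta u(s)\theta^{-1}$ and $n(\zeta s)=n(s)$.
\end{lem}
\begin{proof}
By Lemma \ref{sl2}, $g_{\eta(s)}\in\exp(c\eta(s))\,n_{\eta(s)}\,\omega(\CC^*)U^-$ for a constant $c\neq0$. The set $U^-n_\eta LU^-$ is open in $G$, and factorization in it is unique. So $g_{\gamma^\flat(r)}\in u^\flat(r)n(r)U^-$, with holomorphic factors and $\log u^\flat=c\eta(s)+O(r^3)$. By \eqref{equiv},
$$g_{\gamma(s)}=r^{-\omega}g_{\gamma^\flat(r)}r^\omega\in u\,n\,s^\omega U^-,\qquad u=r^{-\omega}u^\flat r^\omega .$$
Here $\log u=cs\eta+O(r^4)$. Uniqueness of the factorization shows that $u$ and $n$ depend only on $s$. The last two relations follow from \eqref{equiv} with $h=\theta$.
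\end{proof}

\section{Concrete curves}

Let $E_0$ be the elliptic curve $y^2=x^3+1$, with $\zeta$ acting by $x\mapsto\zeta x$. We identify $\Pic^0E$ with $E_0$. For $\gamma\in\fc$ the bundle $\cE_\gamma$ is induced from an $S$-bundle, so every character $\alpha$ of $S$ gives a homomorphism $\alpha_A:A\to E_0$. Together they give an isomorphism
\begin{equation}\label{A}
A\simeq\Hom_{\ZZ[\zeta]}(X^*(S),E_0),
\end{equation}
where $\zeta$ acts on $X^*(S)$ by $\alpha\mapsto\alpha\circ\theta$.

Indeed, both sides are connected of dimension $4$, so it suffices to check injectivity. If the $S$-bundle of $\gamma$ is trivial, there is $\sigma\in\fs$ with $\bar\lambda\gamma+\lambda\sigma\in\Lambda$ for all $\lambda\in\Omega$. Comparing $\theta^{-1}(\gamma+\sigma)$ with $\bar\zeta\gamma+\zeta\sigma$ shows that $(\bar\zeta-\zeta)\sigma^+\in\Lambda\cap\fc=0$. Hence $\gamma=(\gamma+\sigma)^+\in\Lambda^+$.

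\subsection{Plane sextics}
Let $b$ be a binary sextic with distinct roots. The rational elliptic surface $y^2=x^3+b$ has only irreducible fibres. Its Mordell--Weil lattice is therefore $E_8$, and the roots are the sections for which $x$ and $y$ are forms of degrees $2$ and $3$ \cite[\S10]{Sh}.

The automorphism $x\mapsto\zeta x$ has order $3$ and fixes no nonzero section. The Weyl group of $E_8$ has a single conjugacy class of such elements, and the roots represent all nonzero classes modulo $1-\zeta$ \cite[Lemma 2.1]{RT}. We may thus choose a $\ZZ[\zeta]$-linear isometry of the Mordell--Weil lattice with $X^*(S)$, which we call a \emph{marking} of $b$.

Let $D\subset\PP^2$ be the smooth curve $s^6=b$, of genus $10$. Let $R\subset D$ be the set of six points where $s=0$. A section $(x,y)$ gives a morphism $(x/s^2,y/s^3):D\to E_0$. It is equivariant for $\mu_6$, acting on $D$ by scaling $s$. By \eqref{A} we obtain a $\mu_6$-equivariant morphism
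$$\pi:D\to A.$$
As $0$ is the only fixed point of $\mu_6$ in $A$, we have $\pi(R)=0$. For $w\in R$ let $\gamma_w\in\fc$ be the derivative of $\pi$ at $w$; it is defined up to a scalar.

\begin{lem}\label{curve}
\begin{enumerate}
\item For each root $\alpha$ the map $\alpha_A\circ\pi$ has degree $6$, and its fibre over $0$ is $R$.
\item The six vectors $\gamma_w$ are regular, pairwise nonproportional, and span $\fc$.
\item The curve $\tilde D=D\times_A\tilde A$ is connected.
\item For $p\in D\setminus R$, the Weyl group orbit of $\pi(p)$ in $\Hom(X^*(S),E_0)$ determines $b$ up to ${\rm GL}_2$.
\end{enumerate}
\end{lem}
\begin{proof}
For a root $(x,y)$ the form $x$ does not vanish at any zero of $b=y^2-x^3$, since these zeros are simple. So $x/s^2$ has polar divisor $2R$. This proves (1) and the regularity of $\gamma_w$.

No nonzero section gives a constant map, so $\pi(D)$ generates $A$. Thus $\fc^*$ embeds in the space of holomorphic differentials on $D$ on which $\mu_6$ acts by its standard character. This is the four-dimensional space of binary cubics inside $\HH^0(K_D)=\HH^0(\cO_D(3))$. Under this identification $\gamma_w$ is evaluation at $w$, which proves (2).

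If $\tilde D$ were disconnected, some intermediate triple cover of $A$ would become trivial on $D$. Then $\alpha_A\circ\pi$, for some root $\alpha$, would factor through $1-\zeta:E_0\to E_0$. So $D$ would be a double cover of $E_0$. This is impossible, as a smooth plane sextic has gonality $5$.

Finally, $\pi(p)$ is the restriction map $K^\perp\to\Pic^0(E_0)$ of the del Pezzo surface $y^2=x^3+b$, where $E_0$ is embedded as the anticanonical curve given by $p$. This map determines the surface \cite{FM}: after blowing down to $\PP^2$, it recovers the plane cubic together with the eight points on it. The zeros of $b$ correspond to the singular members of the anticanonical pencil, and (4) follows.
\end{proof}

\subsection{The bundles $\cN(q,K)$}\label{bundles}
Let $W\subset\tilde D$ be the preimage of $R$. It has $486$ points. A point $w\in W$ inherits a vector $\gamma_w$ from $R$. Its image in $\tilde A$ is the class of some $\mu^+$, and we put $h_w=h_\mu\in\Gamma$.

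The diagonal action of $\mu_3$ on $\tilde D$ commutes with $\Gamma$ and has fixed locus $W$. The quotient
$$C=\tilde D/\mu_3$$
is an \'etale $\Gamma$-cover of the genus two curve $D/\mu_3$, so it has genus $82$. We regard $W$ also as a subset of $C$.

Let $q\subset V$ be a line such that
\begin{equation}\label{nondeg}
\gamma_w(q,\cdot,\cdot)\ \text{ is nondegenerate on } V/q \text{ for all } w .
\end{equation}
By Section \ref{cartan} and Lemma \ref{curve}(2) this holds for $q_0$, hence for general $q$. Let $K\subset V$ be a $4$-plane none of whose $\Gamma$-translates contains $q$.

\begin{defn}
We let $\cN(q,K)$ be the sheaf of $(V/q)^*$-valued functions on $C$ which are regular outside $W$, and which have at most a simple pole at each $w\in W$, with polar part in the $4$-plane $\gamma_w(q,h_wK,\cdot)$.
\end{defn}

This is a vector bundle of rank $8$ with determinant $\cO(4W)$, so its slope is $243$. For $h\in\Gamma$ we have
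\begin{equation}\label{deck}
h^*\cN(q,K)=\cN(q,hK).
\end{equation}

\section{A fibration by curves}

For $h,k\in H$ and $\gamma\in\fc$ with $k^{-1}\gamma\in\cU$, put
$$\Phi(h,k,\gamma)=h\,k\,g_{k^{-1}\gamma}\,U^-\in G/U^-.$$
By \eqref{period} this depends only on the class of $\gamma$ in $\tilde A$. By \eqref{equiv} its image in $X$ depends on $k$ only through $q=kq_0$. We denote this image by $x(h,q,\gamma)$.

The map $x$ is rational on $H\times\PP(V)\times\tilde A$. Indeed, the bundles $\bar\cF_{k^{-1}\gamma}$ form a holomorphic bundle on the projective variety $\PP^1\times\PP(V)\times\tilde A$. It comes with a trivialization along $z_0$ and, by Lemma \ref{gauge}, with a reduction to $P^-$ along $0$. These data are algebraic by GAGA. The point $x(1,q,\gamma)$ is obtained by transporting the reduction from $0$ to $z_0$ in a trivial bundle on $\PP^1$.

\subsection{The curves stay in $\cU$}

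\begin{prop}\label{nojump}
If $q=kq_0$ satisfies \eqref{nondeg}, then $k^{-1}\gamma\in\cU$ for every $\gamma\in\fc$ lying over $\pi(D\setminus R)$.
\end{prop}
\begin{proof}
Replacing $\fc$ by a conjugate, we may assume that $k=1$. The maps $\exp(-z\mu^-)$ glue the $\cE_\gamma$ into an equivariant bundle on $E\times A$, which is trivial along $0\times A$. Let $\Sigma\to D$ be a double cover branched at $R$, and let $\cE$ be the pull-back of this bundle to $E\times\Sigma$. By Lemma \ref{curve}(1), each root summand of $\ad\cE$ is the pull-back of the Poincar\'e bundle under a map of degree $12$. So it has self-intersection $-24$, and
$$\ch_2(\ad\cE)=-12\cdot240=-2880 .$$

Over a small disc around each of the six ramification points, replace the family $\cE_{\gamma(s)}$ by the family $\cE_{\gamma^\flat(r)}$ of \eqref{flat}, gluing by $r^\omega$. Call the result $\cE^\flat$. In the smooth trivializations $\exp(\bar z\gamma)$ and $\exp(\bar z\gamma^\flat)$ the gluing map is still $r^\omega$, which is independent of $z$. Since $G$ is simply connected, $\cE^\flat$ and $\cE$ are topologically isomorphic.

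By Lemma \ref{gauge} the modifications at $z=0$ of the fibres of $\cE^\flat$ glue to a bundle $\cF$ on $E\times\Sigma$. Locally $\ad\cF$ is obtained from $\ad\cE^\flat$ by replacing $\g_j$ with $z^{-j}\g_j$. Let $\mathcal G_j$ be the bundle on $0\times\Sigma$ formed by the graded pieces $\g_j$. A constant vector in $\g_j$ acquires the factor $r^j$ on each disc, so $\deg\mathcal G_j=6j\dim\g_j$.

The normal bundle of $0\times\Sigma$ is trivial. In $K$-theory we therefore have $[\ad\cF]=[\ad\cE^\flat]+\sum_jj[\mathcal G_j]$, and
$$\ch_2(\ad\cF)=-2880+6\sum_jj^2\dim\g_j=-2880+6\cdot480=0 .$$

Hence $\ch_2(\ad\bar\cF)=0$ for the corresponding bundle $\bar\cF$ on $\PP^1\times\Sigma$. By Riemann--Roch, $\ad\bar\cF\otimes\cO_{\PP^1}(-1)$ has Euler characteristic zero. The bundle $\bar\cF$ is trivial on the fibres $r=0$ by Lemma \ref{sl2}, and thus on the general fibre. So the direct image of $\ad\bar\cF(-1)$ on $\Sigma$ vanishes, and its first higher direct image is a torsion sheaf of length zero. Thus $\HH^1(\ad\bar\cF(-1))=0$ on every fibre. By Grothendieck's classification $\bar\cF$ is trivial on every fibre, and Lemma \ref{exist} applies.
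\end{proof}

\subsection{Recovering the parameters}

\begin{lem}\label{recover}
Let $\gamma,\gamma'\in\fc$ have classes in $A$ on which no $\alpha_A$, with $\alpha$ a root, vanishes. If $x(h,q,\gamma)=x(h',q',\gamma')$, then $h'\in hN$ and $q'\in Nq$, and the two classes are conjugate under the Weyl group.
\end{lem}
\begin{proof}
Write $q=kq_0$ and $q'=k'q_0$. Let $\varphi$ and $\varphi'$ be the framings of $k^{-1}\gamma$ and $k'^{-1}\gamma'$, and put
$$f(z)=k'\varphi'(z)\,(h'k')^{-1}hk\,\varphi(z)^{-1}k^{-1}.$$
The assumption says that $\psi'(0)(h'k')^{-1}hk\,\psi(0)^{-1}\in P^-$. By Lemma \ref{gauge}, $f$ is holomorphic at $0$ and $f(0)q=q'$. So $f$ is an equivariant isomorphism $\cE_\gamma\to\cE_{\gamma'}$.

Both adjoint bundles have $\fs$ as their space of global sections. Hence $f$ takes values in $N_G(S)$, which gives the assertions about $q'$ and $\gamma'$. The assertion about $h'$ follows from $f(z_0)=\exp(\bar z_0\gamma')h'^{-1}h\exp(-\bar z_0\gamma)$.
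\end{proof}

\subsection{Completing the curves}

\begin{prop}\label{complete}
Let $b$ be a marked sextic and let $q$ and $h$ be general. The map $x(h,q,\cdot)$ on $\tilde D\setminus W$ extends to a morphism $\nu:\tilde D\to Y$ with
$$\nu^*F=W,\qquad \deg\nu^*\cL=8\cdot486 .$$
The pull-back of $\hat Y$ under $\nu$ is isomorphic to the pull-back of the bundle $\Gr(4,\cN(q,h^{-1}K_0))$ from $C$.
\end{prop}
\begin{proof}
Write $q=kq_0$. By Proposition \ref{nojump}, $\Phi(h,k,\cdot)$ is defined on all of $\tilde D\setminus W$. By Lemmas \ref{curve}(1) and \ref{recover}, the image points in $X$ have finite stabilizers in $H$. So they do not lie on $He$.

Let $w\in W$, with local coordinate $s$, and put $h_1=hh_w^{-1}k$. By \eqref{period} and Lemma \ref{local}, near $w$ we have $\Phi=h_1u(s)n(s)s^\omega U^-$. As $h$ is general, $h_1e$ lies in the big cell. Thus
$$\Phi=u_1(s)\,n_1(s)\,s^\omega U^-$$
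with holomorphic $u_1(s)\in U^-$ and $n_1(s)\in n(0)L$. Since $\theta$ commutes with $h_1$, we again have $u_1(\zeta s)=\theta u_1(s)\theta^{-1}$ and $n_1(\zeta s)=n_1(s)$.

The arc $u_1(s)e$ therefore has $x_1=O(s^2)$ and $x_2=O(s)$, while $x_3$ is constant modulo $s^3$. The arc is immersed, being a translate of $u(s)e$. So $x_2$ vanishes to order exactly one, and the arc lifts to $Y$ and meets $F$ transversally.

Applying $\Phi$ to a lowest weight vector of the representation with highest weight $\omega$ gives a section of $\nu^*\cL^{-1}$. It has no zeros or poles outside $W$. The factor $s^\omega$ gives it a pole of order $(\omega,\omega)=8$ at each $w$. This computes the degree.

The groups $U^-$ and $\omega(\CC^*)$ act trivially on the fibre of $\hat X$ over the base point of $G/P^-$. So $\Phi$ identifies the pull-back of $\hat X$ with $\tilde D\times\Gr(4,V_8)$. In this trivialization the constant plane $K_0$ of Section \ref{blow} becomes $n_1(s)^{-1}K_0$, which is constant modulo $s^3$.

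The element $u_1(0)\in\exp\g_{-3}$ fixes $V_8$ pointwise, and $u_1(0)^{-1}h_1\in Q$ has $L$-component $n_1(0)n(0)^{-1}$. Hence
$$n_1(0)^{-1}K_0=n(0)^{-1}(h_1^{-1}K_0\bmod q_0),$$
and $n(0)^{-1}$ acts by taking orthogonal complements. Transported by $k$ to $V/q$, this plane is the orthogonal complement of $h_wh^{-1}K_0\bmod q$ for the form $\gamma_w(q,\cdot,\cdot)$. Its annihilator is $\gamma_w(q,h_wh^{-1}K_0,\cdot)$. Since $s^3$ is a local coordinate on $C$, the dual of $\nu^*\cV'$ is the pull-back of $\cN(q,h^{-1}K_0)$, up to a line bundle. Dual bundles of rank $8$ have the same $\Gr(4,\cdot)$, so the proof is complete.
\end{proof}

\subsection{The fibration}
Let $\mathcal M$ be the moduli space of binary sextics with distinct roots. Choose a smooth irreducible threefold $\cB_0$ of marked sextics which dominates $\mathcal M$. Put $\cB=\cB_0\times\PP(V)\times H$; it has dimension $3+8+80=91$.

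\begin{prop}\label{fibration}
There are dense open subsets $\cB^\circ\subset\cB$ and $Y^\circ\subset Y$, a finite \'etale map $\rho:\cB^\circ\to Z$ and a smooth proper map $Y^\circ\to Z$, with the following property. The components of the fibre over $z\in Z$ are the curves $\nu(\tilde D)$ with parameters in $\rho^{-1}(z)$. The set $\cB^\circ$ may be taken inside any given dense open subset.
\end{prop}
\begin{proof}
Let $\cD\to\cB$ be the family of the curves $\tilde D$. The maps $\nu$ form a rational map ${\rm ev}:\cD\dashrightarrow Y$. As a map to a projective closure of $Y$ it is defined in codimension one. After shrinking $\cB$ it is therefore a morphism to $Y$.

The natural map
$$\rho:\cB\to\mathcal M\times\big(N\backslash\PP(V)\big)\times H/N$$
is generically finite. By Lemmas \ref{recover} and \ref{curve}(5), its pull-back to $\cD$ is constant on the fibres of ${\rm ev}$ over $Y\setminus F$. So ${\rm ev}$ is generically finite, and it is dominant because $\dim\cD=92$. It also follows that $\rho$ factors through a rational map $f$ on $Y$.

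By \eqref{KY} and Proposition \ref{complete},
$$\deg\nu^*K_Y=(139-17\cdot8)\cdot486=1458=81\cdot18=\deg K_{\tilde D}.$$
Thus the ramification divisor of ${\rm ev}$ has degree zero on the fibres of $\cD\to\cB$, and so it misses the general fibre.

Choose an open set $Z$ in the target of $\rho$ over which $\rho$ is finite \'etale and ${\rm ev}$ is \'etale. Put $\cB^\circ=\rho^{-1}(Z)$, and let $Y^\circ$ be the image of $\cD|_{\cB^\circ}$. The composite of $f$ with this surjective \'etale map is a smooth proper morphism. Hence $f:Y^\circ\to Z$ is also a smooth proper morphism.
\end{proof}

\section{Variation of the bundles $\cN(q,K)$}

In this section the marked sextic $b$ is fixed. For $a\in I$ put
$$W_a=\{w\in W: h_w\in t_{-a}\Gamma_0\}\subset C .$$
These nine sets have $54$ points each.

Let $\cS$ be a simple bundle on $C$ which is isomorphic to all its $\Gamma$-translates. Then a central extension of $\Gamma$ by $\CC^*$ acts on $\cS$, and its commutator is an alternating form on $\Gamma$. If this form is nondegenerate, then $h^0(\cS)$ is divisible by $9$.

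\subsection{A projective model of $C$}

\begin{lem}\label{delta}
There is a line bundle $\cO(1)$ on $C$ with sections $\delta_a$, $a\in I$, having divisors $W_a$. The map $\delta=(\delta_a):C\to\PP^8$ satisfies
\begin{equation}\label{heis}
\delta\circ t_c=(\delta_{a+c})_a,\qquad \delta\circ\chi=(\chi(a)^2\delta_a)_a ,
\end{equation}
and $\delta(w)=(m_a(\gamma_w))_a$ when $h_w=1$. The $\delta_a$ form a basis of $\HH^0(\cO(1))$.
\end{lem}
\begin{proof}
For $\gamma\in\cU$ the element $\tau_\gamma$ inverts $\theta$, so it induces an outer automorphism of ${\rm SL}(V)$. There is thus a nondegenerate bilinear form $\beta_\gamma$ on $V$, unique up to a scalar, with
$$\beta_\gamma(hv,\tau_\gamma h\tau_\gamma^{-1}v')=\beta_\gamma(v,v')\quad\text{for } h\in{\rm SL}(V).$$
Replacing $\tau_\gamma$ by $h_1\tau_\gamma h_2$ replaces this form by $\beta_\gamma(h_2v,h_1^{-1}v')$. By Proposition \ref{nojump} with $k=1$, and by \eqref{equiv} and \eqref{period}, we obtain a holomorphic map $\beta$ from $C\setminus W$ to nondegenerate forms modulo scalars.

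Near a point $w$ with $h_w=1$, the form is $\beta_{\gamma^\flat(r)}(r^\omega v,r^\omega v')$. At $r=0$ we have $\gamma^\flat=\eta=\gamma_w(v_0,\cdot,\cdot)$. By Lemma \ref{sl2} the element $\tau_\eta$ commutes with ${\rm Sp}(\eta)$. So $\beta_\eta$ is a combination of $v_0^*\otimes v_0^*$ and $\eta$ with nonzero coefficients.

All the elements $\gamma$ and $\gamma^\flat$ considered here are fixed by $\Gamma_0\subset Q$. Their forms are therefore eigenvectors of $\Gamma_0$, and by continuity they pair $v_a$ only with $v_{-a}$. Put $\delta=(\beta(v_a,v_{-a}))_a$. No coordinate vanishes outside $W$, and \eqref{period} gives \eqref{heis}.

Up to a scalar, $r^\omega$ multiplies $v_0$ by $r^3$ and fixes $V_8$. So $\delta$ extends over $w$ with the stated value, and $\delta_0$ vanishes there like $r^6=s^3$, that is, to order one on $C$. Together with \eqref{heis} this shows that $\delta_a$ has divisor $W_a$.

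By \eqref{heis} the $\delta_a$ are linearly independent, and $\cO(1)$ is $\Gamma$-invariant with nondegenerate commutator form. Suppose that the $\delta_a$ do not span. Then $h^0(\cO(1))\geq18$.

We claim that $\delta$ is birational onto its image. If $h_w=1$, the fibre of $\delta$ through $w$ is contained in the reduced divisor $W_0$. At a point $w'$ with $h_{w'}=\chi$ we have $\delta_a/\delta_{-a}=-\chi(a)$ for $a\neq0$. So $\delta(w')=\delta(w)$ forces $\chi=1$, and then $w'=w$ by Lemma \ref{curve}(2). This proves the claim.

Thus $C$ is birational to a nondegenerate curve of degree $54$ in $\PP^{17}$. Since $53=3\cdot16+5$, Castelnuovo's bound \cite[III.2]{ACGH} limits its genus to $3\cdot16+3\cdot5=63$. But $C$ has genus $82$.
\end{proof}

\subsection{Some bundles of rank two}
Let $0\neq d\in I$. Let $\varrho:W_d\to\CC^*$ be a function with $\varrho\circ\chi=\chi(d)^2\varrho$ for all $\chi\in\Gamma_0$. Define $\cR(d,\varrho)\subset\cO(W_d)^2$ as the sheaf of pairs $(f_1,f_2)$ such that, at each $w\in W_d$, the polar part of $f_1$ is $\varrho(w)$ times that of $f_2$. It contains $\cO^2$ and has degree $54$. The group $\Gamma_0$ acts on it, once the action on $f_1$ is twisted by a character.

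\begin{lem}\label{ranktwo}
The bundle $\cR=\cR(d,\varrho)$ is semistable, and $h^0(\cR)\leq8$.
\end{lem}
\begin{proof}
If $\cR$ is unstable, its maximal destabilizing line subbundle is $\Gamma_0$-invariant and has degree greater than $27$. The two coordinate axes have degree $0$. So the subbundle is generically spanned by $(f,1)$, where $f\circ\chi=\chi(d)^2f$ and $f\neq 0$. In particular $f$ is not constant. The degree of the subbundle is at most $54-\deg f$, and $\deg f$ is divisible by $9$. Hence $\deg f\leq18$.

Let $t=t_c$ with $c\neq0$. The product $f\cdot(f\circ t)\cdot(f\circ t^2)$ descends to a function of degree at most $2$ on $C/\langle\Gamma_0,t\rangle$. This curve has genus $4$ and has an automorphism of order $3$ without fixed points, so it is not hyperelliptic. The product is therefore constant.

Fix a zero $p$ of $f$. For each of the four directions $\pm c$, one of the points $t_cp$ and $t_{-c}p$ must then be a pole. These four poles lie in different $\Gamma_0$-orbits. So $\deg f\geq36$, a contradiction.

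For the second assertion, decompose $\HH^0(\cR)$ under $\Gamma_0$. By Lemma \ref{delta}, each eigenvector has the form
$$\big(\lambda_1\,\delta_{2d+c}/\delta_d,\ \lambda_2\,\delta_{d+c}/\delta_d\big),\qquad c\in I,\quad\lambda_1,\lambda_2\in\CC .$$
The values $c=0$ and $c=-d$ give just the constant sections. Each of the seven other values contributes at most one dimension, and only if $\varrho$ is proportional to $\delta_{2d+c}/\delta_{d+c}$ on $W_d$.

At the six points with $h_w=t_{-d}$ this ratio equals $m_{c+d}(\gamma_w)/m_c(\gamma_w)$. For $c=d$ it is constant. For the six values $c\notin\mathbb F_3d$ it is not constant, because the $\gamma_w$ span $\fc$. So at most six of the seven values contribute.
\end{proof}

\subsection{A degeneration}

\begin{lem}\label{limit}
Let $d_1,\dots,d_4$ represent the four directions in $I$. The family $\cN(q,K)$ has a flat limit of the form
$$\cN_*=\bigoplus_{i=1}^4\cR(d_i,\varrho_i)\otimes\cO(4).$$
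\end{lem}
\begin{proof}
Take $q=q_0$, and let $K(\epsilon)$ be spanned by the four vectors
$$v_{d_i}+\epsilon(v_{-d_i}+v_0).$$
For $\epsilon\neq0$ this plane contains none of the $v_a$, so $\cN(q_0,K(\epsilon))$ is defined. We let $\epsilon$ tend to $0$.

Let $h_w=t_{-a}\chi$. If $a$ is none of the $d_i$, the plane of polar parts at $w$ tends to the span of the four vectors $v^*_{a-d_j}$. If $a=d_i$, it tends to the span of the three vectors $v^*_{d_i-d_j}$, $j\neq i$, and of
$$v_{d_i}^*-\chi(-d_i)v_{-d_i}^* .$$

Write a section of the limit as $\sum_{c\neq0}f_cv_c^*$. Then $f_c$ may have arbitrary simple poles along the four divisors $W_{c+d_j}$. For $c=\pm d_i$ none of these is $W_{d_i}$. In addition, $f_{d_i}$ and $f_{-d_i}$ may have simple poles along $W_{d_i}$, with polar parts in the ratio $-\chi(d_i)$.

Multiply $f_c$ by the section $\Delta_c=\prod_j\delta_{c+d_j}$ of $\cO(4)$. This gives the asserted decomposition, with
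$$\varrho_i(w)=-\chi(d_i)\,\Delta_{d_i}(w)/\Delta_{-d_i}(w).$$
By \eqref{heis}, an element $\chi'\in\Gamma_0$ multiplies $\varrho_i$ by $\chi'(d_i)\chi'(d_i)^{16}=\chi'(d_i)^2$, as required.
\end{proof}

\begin{prop}\label{vary}
The general bundle $\cN(q,K)$ is semistable. There is no polystable bundle which is isomorphic to $\cN(q,K)$ for all $(q,K)$ in a dense open set.
\end{prop}
\begin{proof}
By Lemmas \ref{ranktwo} and \ref{limit} the limit $\cN_*$ is semistable, and semistability is an open condition.

Suppose that $\cN$ is a polystable bundle as in the second assertion. By \eqref{deck} it is isomorphic to its $\Gamma$-translates. So $\Gamma$ permutes the isomorphism classes of its stable summands. As $\Gamma$ is a $3$-group and the rank $8$ is prime to $3$, some class is fixed. Write it as $\cS\otimes\cO(4)$. Then $\cS$ is stable, $\Gamma$-invariant, and of slope $243-216=27$.

By semicontinuity there are nonzero maps in both directions between $\cS\otimes\cO(4)$ and $\cN_*$. Since the slopes agree, $\cS$ is a subsheaf of some $\cR(d_i,\varrho_i)$ and a quotient of some $\cR(d_j,\varrho_j)$. The latter is generically generated by its sections. So Lemma \ref{ranktwo} gives
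$$1\leq h^0(\cS)\leq8 ,$$
and the commutator form of $\cS$ is degenerate.

If $\cS$ has rank two, then $\cS=\cR(d_i,\varrho_i)$ and $\det\cS=\cO(1)$. The square of the commutator form of $\cS$ is then nondegenerate, a contradiction.

Suppose that $\cS$ has rank one, and let $\Gamma_1$ be the radical of the form. It has order $9$ or $81$. The extension splits over $\Gamma_1$, so $\cS$ descends to $C/\Gamma_1$. Thus $|\Gamma_1|$ divides $27$, and $|\Gamma_1|=9$. A nonzero $\Gamma_1$-eigenspace in $\HH^0(\cS)$ then has dimension at least $3$. It is the space of sections of a line bundle of degree $3$ on the curve $C/\Gamma_1$ of genus $10$. This contradicts Clifford's theorem.
\end{proof}

\section{The Cox rings}

\subsection{The main theorem}

\begin{thm}\label{main}
Let $X'$ be a complex flag variety of type $E_8$ whose set of marked nodes contains $2$ and $5$, for instance the full flag variety. Then the Cox rings of $\Bl_{\rm pt}X'$ and $\Bl_\Delta(X'\times X')$ are not finitely generated. In other words, neither blow-up is a Mori dream space.
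\end{thm}
\begin{proof}
The preimage of a big cell under $\Bl_\Delta(X'\times X')\to X'$ is the product of that cell with $\Bl_{\rm pt}X'$. So $\Cox(\Bl_{\rm pt}X')$ is a quotient of a localization of $\Cox(\Bl_\Delta(X'\times X'))$ at one element. Moreover, the smooth map $X'\to\hat X$ preserves multiplicities. So $\Cox(\Bl_{\hat e}\hat X)$ is the part of $\Cox(\Bl_{\rm pt}X')$ whose degrees lie in a subgroup. By Lemma \ref{change} it is therefore enough to show that $\Cox(\hat Y)$ is not finitely generated. Suppose that it is.

By Proposition \ref{vary} we may choose $\cB^\circ$ in Proposition \ref{fibration} so that $\cN(q,h^{-1}K_0)$ is semistable for every $(b,q,h)\in\cB^\circ$. The preimage of $Y^\circ$ in $\hat Y$ is proper over $Z$. Let $M$ be the relative anticanonical bundle of $\hat Y\to Y$. By Proposition \ref{complete} and Lemma \ref{grass}(1), $M$ is nef on the fibres over $Z$. It is also ample relative to $Y$, and $\cL$ has positive degree on the curves $\nu(\tilde D)$. Thus $iM+j\cL$ is ample on the fibres for all $i,j>0$.

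By Lemma \ref{semi}, $M$ is semiample on a very general fibre. Pull it back to $\tilde D$ and take products of $\mu_3$-translates of sections. This shows that the relative anticanonical bundle of $\Gr(4,\cN(q,h^{-1}K_0))\to C$ is semiample for very general $(b,q,h)$.

Fix a very general $b$. By Lemma \ref{grass}(2), the very general bundle $\cN(q,K)$ belongs to a countable list of polystable bundles. The parameters $(q,K)$ giving any one of these form a constructible set. So one of these sets contains a dense open set, which contradicts Proposition \ref{vary}.
\end{proof}

\subsection{Consequences}
Let $V(\lambda)^a$ be the associated graded module of the PBW filtration on the simple module $V(\lambda)$. By \cite[Sect.~3]{H1}, the ring $\bigoplus_\lambda(V(\lambda)^a)^*$ is the associated graded ring of $\Cox(G/B)$ for the order of vanishing at a point. Given an enumeration of the positive roots and a monomial order, Vinberg's semigroup of essential signatures records the lowest monomials of all sections, written in the corresponding coordinates on the big cell \cite{G2}.

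\begin{cor}
In type $E_8$, none of the following is finitely generated:
\begin{enumerate}
\item the ring formed by the images of all Gaussian maps on $G/B$, of all orders and for all pairs of line bundles;
\item the degenerate coordinate ring $\bigoplus_\lambda(V(\lambda)^a)^*$;
\item the semigroup of essential signatures, for any enumeration of the positive roots and any monomial order refining the total degree.
\end{enumerate}
\end{cor}
\begin{proof}
The first two rings are the quotients of the Cox rings in Theorem \ref{main} by the equation of the exceptional divisor. The order of vanishing is bounded on the nonzero sections of each line bundle. So lifts of generators of the quotient, together with that equation, would generate the Cox ring. If the semigroup in (3) were finitely generated, the initial forms of sections realizing its generators would generate the ring in (2).
\end{proof}

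The curves $\tilde D$ also bear directly on the conjecture in \cite{LMP}.

\begin{cor}\label{lmp}
For all sufficiently large primes $p$, the blow-up of $E_8/P_2\times E_8/P_2$ along the diagonal is not Frobenius split in characteristic $p$. In particular, the LMP-conjecture is false.
\end{cor}
\begin{proof}
The \'etale map ${\rm ev}$ of Proposition \ref{fibration} reduces to characteristic $p$ for almost all $p$. The resulting curves cover a dense subset of $Y$. By Proposition \ref{complete}, every nonzero section $f$ of $\cL^m$ on $X$ then satisfies $\ord_Ff\leq8m$.

A splitting of $\Bl_\Delta(X\times X)$ induces one of $\Bl_eX$, by the product decomposition over a big cell. The latter is given by a section of $\cL^{17(p-1)}$ with multiplicity at least $91(p-1)$ at $e$. The $(p-1)$-th power of the product of all coordinates occurs in this section (see \cite[Sect.~3]{T}). Let $f$ be the $\omega$-eigencomponent containing that monomial, so that ${\rm wt}(f)=136(p-1)$. By \eqref{ord},
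$$\ord_Ff\geq(3\cdot91-136)(p-1)=137(p-1)>8\cdot17(p-1).$$
This is a contradiction.
\end{proof}

\end{document}
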